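\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ext}{\mathrm{ext}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Low-Rank Quadratic Programs and Linear Support Vector Machines\\ in Least-Squares Time}
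\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A convex quadratic program with $n$ variables, $m$ equality constraints and a factored objective matrix of rank $k$ is described by $O(nd)$ numbers, where $d=k+m$. Linear support vector machines (SVMs) are the standard example. Gu, Song and Zhang solved such programs to accuracy $\epsilon$ in time $\wt O(nd^{(\omega+1)/2}\log(n/\epsilon))$, where $\omega$ is the matrix multiplication exponent. They assumed $d^{\omega-1}\le n$ and a feasible point well inside the orthant, and they asked for a nearly-linear dependence on the rank. Liu, Peng, Tang, Weng and Yang later obtained $\wt O(nd+d^6\sqrt n)$.

We give a randomized algorithm with expected running time
\[
\wt O\big((nd+d^{\omega})\log(n/\epsilon)\big)
\]
for polynomially bounded programs. It needs no relation between $n$ and $d$ and no interior feasible point. The bound is that of solving one dense least-squares problem of the same size. In particular:
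\begin{itemize}
\item A linear SVM on $n$ points in $\R^d$ can be trained in this time, which is nearly linear in the input size whenever $d^{\omega-1}\le n$.
\item For linear programs with $d$ equality constraints, the bound improves on the $\wt O(nd+d^{2.5})$ time of van den Brand et al.
\end{itemize}
The algorithm is an interior point method with $\wt O(\log(n/\epsilon))$ iterations. Each step is found by a first-order method that uses sketched matrix-vector products.
\end{abstract}

\section{Introduction}

We study high-accuracy algorithms for convex quadratic programs (QPs) whose objective matrix is given in factored form.

\begin{definition}[Low-Rank Quadratic Programming]\label{def:qp}
The input consists of $U,V\in\R^{n\times k}$ such that $Q=UV^\top$ is symmetric positive semidefinite, together with $c\in\R^n$, $A\in\R^{m\times n}$ and $b\in\R^m$. The task is to solve
\begin{align}\label{eq:qp}
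\min_{x\in\R^n}\ \tfrac12x^\top Qx+c^\top x\qquad\text{s.t.}\quad Ax=b,\quad x\ge0.
\end{align}
We write $d:=k+m$.
\end{definition}

Linear programming (LP) is the case $k=0$. The main application with $k>0$ is the training of support vector machines~\cite{cv95}.

\begin{definition}[Linear SVM]\label{def:svm}
For data $X\in\R^{n\times k}$, labels $y\in\{\pm1\}^n$ and $C\in(0,\infty]$, the dual SVM program is
\begin{align*}
\max_{\alpha\in\R^n}\ {\bf1}^\top\alpha-\tfrac12\|X^\top(y\circ\alpha)\|_2^2\qquad\text{s.t.}\quad\alpha^\top y=0,\quad0\le\alpha_i\le C\ \text{ for all }i,
\end{align*}
where $\circ$ is the entrywise product. The program is \emph{hard-margin} if $C=\infty$ and \emph{soft-margin} otherwise.
\end{definition}

Gu, Song and Zhang~\cite{gsz25} gave a high-accuracy algorithm for~\eqref{eq:qp} whose running time is nearly linear in $n$. It exceeds the input size by a factor $d^{(\omega-1)/2}$, and they listed the dependence on $k$ and the dependence on $m$ as open problems. The algorithm of Liu, Peng, Tang, Weng and Yang~\cite{lptwy25} for empirical risk minimization removes this factor when $n\ge d^{10}$. For the special case of LP, van den Brand et al.~\cite{bll21} achieve nearly-linear time when $n\ge d^{1.5}$. Unconstrained least squares takes time $\wt O(nd+d^\omega)$~\cite{nn13}. We show that the same time suffices for~\eqref{eq:qp}.

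\begin{theorem}[Low-rank QP and Linear SVM, informal version of Theorem~\ref{thm:main} and Corollary~\ref{cor:svm}]\label{thm:informal}
Suppose that $\|Q\|_{2\to2}$, $\|c\|_2$ and the entries of some optimal solution of~\eqref{eq:qp} are bounded by a known $\poly(n)$. For all $n$, $k$ and $m$, a randomized algorithm with expected time
\[
\wt O\big((n(k+m)+(k+m)^\omega)\log(n/\epsilon)\big)
\]
finds $x\ge0$ whose objective value is at most the optimum plus $\epsilon$ and which satisfies $\|Ax-b\|_1\le\epsilon(\|A\|_1+\|b\|_1)$. For a polynomially bounded linear SVM on $k$-dimensional data, it finds an exactly feasible $\epsilon$-optimal solution in expected time $\wt O((nk+k^\omega)\log(n/\epsilon))$.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{llll}
\toprule
Reference & Applies to & Time & Nearly linear when\\
\midrule
\cite{lsz19} & QP & $n^{\omega}+n^{2.5-\alpha/2}+n^{2+1/6}$ & \\
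\cite{gsz25} & QP with $d^{\omega-1}\le n$ & $nd^{(\omega+1)/2}$ & $d\le\poly\log n$\\
\cite{lptwy25} & QP & $nd+d^6\sqrt n$ & $n\ge d^{10}$\\
\cite{bll21} & LP & $nd+d^{2.5}$ & $n\ge d^{1.5}$\\
Theorem~\ref{thm:informal} & QP & $nd+d^{\omega}$ & $n\ge d^{\omega-1}$\\
\bottomrule
\end{tabular}
\caption{High-accuracy algorithms, up to subpolynomial factors. Here $\alpha$ is the dual exponent of matrix multiplication.}
\end{table}

The accuracy guarantee for~\eqref{eq:qp} is the same as in~\cite{gsz25}. Throughout their range $d^{\omega-1}\le n$, our time is $\wt O(nd\log(n/\epsilon))$, which is the input size up to logarithmic factors. Since any $\omega>9/4$ may be used~\cite{openai26}, this range includes all $n\ge d^{1.26}$. Outside it the term $d^\omega$ dominates. Lowering that term would speed up the solution of polynomially conditioned dense linear systems, which form a special case. Our bound does not benefit from sparsity of the input; see Section~\ref{sec:conclusion}.

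\subsection{Related Work}

\paragraph{Interior Point Methods.}
The earlier algorithms in the table are interior point methods (IPMs) that take polynomially many short steps and speed them up with dynamic data structures. This approach also gives fast algorithms for LPs with $m=\Theta(n)$~\cite{cls19,jswz21} and for sums of functions of two variables~\cite{jlsz26}. The title of a recent preprint of Song~\cite{song26} announces LP in matrix multiplication time. We know that preprint only through its citation in~\cite{sz26}, so we cannot compare statements or methods, and we claim no priority for LPs with $m=\Theta(n)$. Our iterates stay in a weighted version of the classical wide neighborhood~\cite{mty93}. The use of Lewis weights in IPMs is due to Lee and Sidford~\cite{ls19}, and regularized Lewis weights appear in~\cite{bll21}.

\paragraph{First-Order Methods.}
Our inner solver descends from mirror prox~\cite{nem04} and its optimistic variant~\cite{rs13}. Estimating products with differences of iterates is the variance reduction technique of Carmon, Jin, Sidford and Tian~\cite{cjst19}. Their coordinate method~\cite{cjst20} solves an explicit $n\times n$ matrix game with rows and columns of Euclidean norm at most one to accuracy $1/n$ in time $\wt O(n^2)$, and this fact was our starting point. The averaged Bregman terms come from Alacaoglu and Malitsky~\cite{am22}. We use one such term at every dyadic time scale. The multi-point proximal method of Karmarkar, O'Carroll and Sidford~\cite{kos26} is a related scheme with several centers.

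\paragraph{Sampling and Sketching.}
We rely on $\ell_1$ Lewis weight sampling~\cite{tal90,cp15}. We also prove a one-sided estimate for the Huber loss, which is close to the sparsification results of~\cite{jlls24}. Heavy hitters were used for tall LPs in~\cite{blss20,bll21}. To handle adaptive queries, we separate locating large entries from estimating them, as in~\cite{glp21,lptwy25}.

\section{Technical Overview}

Section~\ref{sec:ov1} describes the step of the IPM. Sections~\ref{sec:ov2} and~\ref{sec:ov3} explain how the step is computed.

\subsection{General Strategy}\label{sec:ov1}

Consider complementary variables $x_i,s_i>0$ with products $w_i=x_is_i$, and a step that multiplies them by $1+\eta\alpha_i$ and $1+\eta z_i$. Newton's method asks for $\alpha_i+z_i=-1$. A few of the $\alpha_i$ or $z_i$ may then be very negative, which forces $\eta$ to be small. We ask instead that
\[
\alpha_i\ge-1,\qquad z_i\ge-1,\qquad\alpha_i+z_i\ge-1,\qquad\text{with at least one equality.}
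\]
This implies $\alpha_i+z_i\le-\frac34-\alpha_iz_i$. Feasible directions of a convex QP satisfy $\sum_iw_i\alpha_iz_i\ge0$, so $\sum_iw_i(\alpha_i+z_i)\le-\frac34\sum_iw_i$. The duality gap therefore falls at a constant rate, and positivity permits a step of constant length. Small constant errors in each $\alpha_i$ and $z_i$ do no harm.

\subsection{Computing a Step: How to Use Inexact Products}\label{sec:ov2}

The step solves a monotone inclusion, and we need it only to constant accuracy in $\ell_\infty$. After scaling by $\ell_1$ Lewis weights, the operator has entries in $[-1,1]$ and the search can be confined to an $\ell_1$ ball of radius $\wt O(d)$. Mirror prox then needs $\wt O(d)$ iterations. An exact matrix-vector product costs $nd$, whereas we can afford only $\wt O(n)$ per iteration.

We group the iterations into dyadic blocks. For a block of length $K$ we compute one product at cost $\wt O(nK)$, with an accuracy that improves with $K$. Comparing it with the cheaper products of the sub-blocks reveals their error, and we feed the correction into the next block. The remaining errors are of second order, and proximal terms absorb them.

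\subsection{Approximate Products: How to Avoid Forming a Projection}\label{sec:ov3}

The usual way to orthogonalize an $n\times d$ matrix costs $nd^{\omega-1}$, which is too much. We define the operator through a sample of $\wt O(d)$ rows, so that the expensive linear algebra involves only $\wt O(d)\times d$ matrices. The symmetric part of the operator is chosen so that a vector with small $\ell_1$ norm and small quadratic form has an image with few large entries. A fixed sketch locates these entries, and fresh randomness estimates them.

\section{Conclusion}\label{sec:conclusion}

For dense input, low-rank QP, linear SVM and LP can all be solved within the least-squares bound $\wt O(nd+d^\omega)$. We leave three questions open.

\paragraph{Sparse input.}
For least squares, $nd$ can be replaced by the number of nonzero entries~\cite{nn13}. We do not prove this for~\eqref{eq:qp}. The obstacle is that the sketch that locates large entries sums many rows, and these sums are dense.

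\paragraph{Bit complexity.}
We count arithmetic operations and do not analyze rounding errors.

\paragraph{General convex blocks.}
The result of~\cite{lptwy25} covers products of arbitrary convex sets of constant dimension. Does our bound extend to that setting?

\paragraph{Roadmap.}
Section~\ref{sec:prelim} collects tools. Section~\ref{sec:qp} states the main theorem and reduces it to minimization over a box. Section~\ref{sec:md} develops the first-order method, and Section~\ref{sec:step} uses it to compute a step. Section~\ref{sec:ipm} analyzes the IPM.

\section{Preliminary}\label{sec:prelim}

\subsection{Notations}

We write $[n]=\{1,\dots,n\}$. For a matrix, $\|A\|_1$ is the sum of the absolute values of the entries. Time counts exact real operations, including comparisons, square roots and draws of a uniform random number. The constant $\omega\ge2$ is any exponent for which $d\times d$ matrices can be multiplied in time $\wt O(d^\omega)$. Inverses, generalized inverses and Cholesky factors then take the same time. The notation $\wt O(f)$ hides factors polylogarithmic in $f$ and in the dimensions. ``With high probability'' means with probability $1-n^{-C}$ for any desired constant $C$. The notation of each of Sections~\ref{sec:qp}--\ref{sec:ipm} is local to that section.

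\begin{definition}[Simple function]
A convex function $\Phi(u)=\sum_j\Phi_j(u_j)$ is \emph{simple} if each $\Phi_j$ is continuous and piecewise quadratic, with $O(1)$ given pieces, on a closed interval containing $0$, and is $+\infty$ outside it. The interval may be unbounded.
\end{definition}

\subsection{Sketching}

We use the Hoeffding, Bernstein, Chernoff and matrix Chernoff inequalities and the Johnson--Lindenstrauss (JL) lemma in their standard forms. We also use the following two results.

\begin{lemma}[\cite{tro11,dmmw12}, with fast matrix multiplication]\label{lem:embed}
Let $M\in\R^{n\times d}$.
\begin{enumerate}[label=(\roman*)]
\item There is a random matrix $\Omega$ with $\wt O(d)$ rows, applicable to a vector in time $\wt O(n)$, such that $\ker(\Omega M)=\ker M$ with probability at least $1/2$.
\item If $M$ has full column rank, then its leverage scores $(M(M^\top M)^{-1}M^\top)_{ii}$ can all be computed within a factor $1.01$, with probability $1-\delta$, in time $\wt O((nd+d^\omega)\log(2/\delta))$.
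\end{enumerate}
\end{lemma}

\begin{lemma}[CountSketch~\cite{ccf04}]\label{lem:cs}
For every $s\ge1$ there is a random matrix $\Sigma$ with $O(s\log n)$ rows and $O(\log n)$ nonzero entries per column that has the following property. Fix $z\in\R^n$ and $\theta>0$ with $\sum_i\min\{z_i^2/\theta^2,1\}\le s$. With high probability, all $z_i$ can be recovered from $\Sigma z$ within $\theta/3$, in total time $\wt O(n)$.
\end{lemma}

\subsection{Regularized Lewis Weights}

Let $B\in\R^{n\times d}$ have full column rank and rows $b_i$. For $\tau\in\R^n_{>0}$ put
\[
H_\tau:=\sum_ib_ib_i^\top/\tau_i,\qquad\cT(\tau)_i:=\max\big\{d/n,\ (b_i^\top H_\tau^{-1}b_i)^{1/2}\big\}.
\]
The next lemma adapts arguments of Cohen and Peng~\cite{cp15}.

\begin{lemma}\label{lem:lewis}
The map $\cT$ has a unique fixed point $\tau^*=\tau^*(B)$. Call $\tau$ \emph{admissible} for $B$ if $2\tau^*\le\tau\le4\tau^*$.
\begin{enumerate}[label=(\roman*)]
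\item We have $d/n\le\tau_i^*\le1$ and $\|\tau^*\|_1\le2d$. Every admissible $\tau$ satisfies
\begin{align}\label{eq:adm}
d/n\le\tau_i\le4,\qquad\|\tau\|_1\le8d,\qquad b_i^\top H_\tau^{-1}b_i\le\tau_i^2.
\end{align}
\item If $\theta_i\ge\theta_0>0$ for all $i$, then $\tau^*(\diag(\theta)B)\le\theta\circ\tau^*(B)/\theta_0$.
\item Admissible weights can be found with probability $1-\delta$ in time $\wt O((nd+d^\omega)\log(2/\delta))$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\tau\le a\tau'$ with $a\ge1$, then $\cT(\tau)\le\sqrt a\,\cT(\tau')$. So $\cT$ is monotone, and it is a $\frac12$-contraction for the metric $\|\ln\tau-\ln\tau'\|_\infty$. This gives the unique fixed point.

(i) If $\tau^*_i>d/n$, then $\tau_i^*=b_i^\top H_{\tau^*}^{-1}b_i/\tau_i^*$ is a leverage score of $\diag(\tau^*)^{-1/2}B$. Leverage scores are at most $1$ and sum to $d$. The last part of~\eqref{eq:adm} follows from $H_\tau\succeq H_{\tau^*}/4$.

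(ii) Multiplying $B$ by a positive scalar does not change $\cT$, so assume $\theta_0=1$. Let primes refer to $\diag(\theta)B$, and let $\tau=\theta\circ\tau^*$. Then $H'_\tau\succeq H_{\tau^*}$, so $\cT'(\tau)\le\tau$. The iterates of $\cT'$ started at $\tau$ therefore decrease to its fixed point.

(iii) The all-ones vector is within distance $\ln n$ of $\tau^*$. Apply $\cT$ approximately, using Lemma~\ref{lem:embed}. After $O(\log\log(4n))$ rounds the distance is at most $0.1$. Multiply the result by $2\sqrt2$.
\end{proof}

\section{Algorithm for Low-Rank QP}\label{sec:qp}

We state the main theorem and derive it from a theorem on box-constrained programs.

\subsection{Main Statement}

\begin{theorem}\label{thm:main}
Consider the program of Definition~\ref{def:qp}, with $d=k+m\ge1$. Let $L\ge1$ be a bound on $\|Q\|_{2\to2}$ and $\|c\|_2$. Let $R>0$ be such that some feasible point lies in $[0,R]^n$, and let $\OPT_R$ be the least objective value of such a point. For $0<\epsilon\le\frac12$, we can find $x\in[0,R]^n$ with
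\[
\tfrac12x^\top Qx+c^\top x\le\OPT_R+\epsilon,\qquad\|Ax-b\|_1\le\epsilon(\|A\|_1+\|b\|_1)
\]
in expected time $\wt O\big((nd+d^\omega)\log(nL(1+R)/\epsilon)\big)$.
\end{theorem}

\begin{corollary}\label{cor:svm}
In Definition~\ref{def:svm}, let the data points have norms at most $\poly(n)$. Suppose that $C\le\poly(n)$, or that $C=\infty$ and the data are separable with margin at least a known $1/\poly(n)$. Then a feasible $\alpha$ whose value is within $\epsilon$ of the optimum can be found in expected time $\wt O((nk+k^\omega)\log(n/\epsilon))$.
\end{corollary}

Both follow from the next theorem, which is proved in Section~\ref{sec:ipm}.

\begin{theorem}\label{thm:box}
Let $M\in\R^{n\times d}$ and $c\in\R^n$, let $N\in\R^{d\times d}$ be invertible, and let
\[
f(x):=\tfrac12\|N^{-\top}M^\top x\|_2^2+c^\top x.
\]
For $0<\epsilon\le\frac12$, we can find $x\in[-1,1]^n$ with $f(x)\le\min_{[-1,1]^n}f+\epsilon\|c\|_1$ in expected time $\wt O((nd+d^\omega)\log(1/\epsilon))$.
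\end{theorem}

\subsection{Proof of Main Statement}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{A symmetric factorization.}
Draw $\Omega$ for $U$ as in Lemma~\ref{lem:embed}, and compute $Y$ with $(\Omega U)Y(\Omega U)=\Omega U$. If $\ker(\Omega U)=\ker U$, then $UY\Omega U=U$. We test this identity on a uniformly random vector in $[0,1]^k$, which almost surely gives the right answer, and we redraw $\Omega$ on failure. Now $Q=UY\Omega Q$. Since $Q$ is symmetric,
\[
Q=UKU^\top,\qquad K:=Y\Omega Q\Omega^\top Y^\top=Y(\Omega U)(\Omega V)^\top Y^\top\succeq0.
\]
This takes expected time $\wt O(nk+k^\omega)$.

\textbf{The penalty.}
We discard the constraints if $A=0$, and otherwise scale them so that $\|A\|_1+\|b\|_1=1$. Let $q$ be the objective and $\ov R:=1+R$. On $[0,R]^n$ we have $|q|\le Z:=2nL\ov R^2$. Define
\[
\wt q(x):=q(x)+\tfrac\delta2\|U^\top x\|_2^2+P\|Ax-b\|_2^2,\qquad\delta:=\frac{\epsilon}{n\ov R^2(1+\|U\|_1^2)},\quad P:=\frac{3Zm}{\epsilon^2}.
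\]
The middle term is at most $\epsilon/2$ on the box. So a point $x$ that minimizes $\wt q$ over the box within $\epsilon/2$ has $q(x)\le\wt q(x)\le\OPT_R+\epsilon$. It also has $P\|Ax-b\|_2^2\le3Z$, which gives $\|Ax-b\|_1\le\epsilon$.

\textbf{Applying Theorem~\ref{thm:box}.}
Substitute $x=\frac R2({\bf1}+x')$. Up to an additive constant, $\wt q$ takes the form of $f$, with $M=\frac R2[U,\ A^\top]$ and $N^\top N=\diag(K+\delta I,2PI)^{-1}$. Let $c'$ be its linear coefficient. Comparing the values at $x'=\pm\sign(c')$ shows that $\|c'\|_1\le\max_{[0,R]^n}|\wt q|\le Z+1+P\ov R^2$. Relative accuracy $1/\poly(ndL\ov R/\epsilon)$ in Theorem~\ref{thm:box} therefore suffices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:svm}]
Take $U=V=\diag(y)X$ and $m=1$. In the soft-margin case take $R=C$. With hard margin $\gamma$, the optimum satisfies $\|\alpha^*\|_1=1/\gamma^2$, so some $R\le\poly(n)$ suffices. Run Theorem~\ref{thm:main} with accuracy $\epsilon/\poly(n)$. Then scale down the entries of the label class with the larger sum until $\alpha^\top y=0$. This moves $\alpha$ by $|\alpha^\top y|\le\epsilon/\poly(n)$ in $\ell_1$, and the objective is $\poly(n)$-Lipschitz on the box.
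\end{proof}

\section{Multilevel Mirror Descent}\label{sec:md}

This section solves a monotone inclusion using only inexact products. We state the guarantee, describe the algorithm, and then bound the errors.

\subsection{Main Statement}

A matrix $F\in\R^{p\times p}$ is \emph{monotone} if $u^\top Fu\ge0$ for all $u$. In that case $|u|_F:=(u^\top Fu)^{1/2}$ is a seminorm.

\begin{definition}\label{def:product}
For $K\ge1$, a vector $f$ is a \emph{$K$-accurate product} for $\Delta\in\R^p$ if
\[
\|f-F\Delta\|_\infty\le\|\Delta\|_1/K+|\Delta|_F/\sqrt K.
\]
\end{definition}

\begin{theorem}\label{thm:md}
Let $F$ be monotone with entries in $[-1,1]$, let $\Phi$ be simple, and let $\Gamma\ge1$ and $0<\epsilon<1$. Suppose that $u^*$ satisfies
\[
\|u^*\|_1\le\Gamma,\qquad|u^*|_F^2\le\Gamma,\qquad\langle\xi,u-u^*\rangle\ge-\Gamma\ \text{ whenever }\xi\in\partial\Phi(u).
\]
Given $Fu^*$, but not $u^*$, we can compute $T=\wt O(\Gamma/\epsilon^3)$ pairs $(u_t,\xi_t)$ with $\xi_t\in\partial\Phi(u_t)$ and averages $\ov u,\ov\xi$, such that
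\[
\frac1T\sum_t\langle\xi_t,u_t-u^*\rangle\le|u^*|_F^2+\epsilon\Gamma,\qquad\|F(\ov u-u^*)+\ov\xi\|_\infty\le\epsilon.
\]
The algorithm requests fewer than $2T$ products, whose parameters $K$ sum to $\wt O(T)$. It uses $\wt O(pT)$ further time.
\end{theorem}

\subsection{Algorithm Structure}

Let $R:=12\Gamma/\epsilon$. Let $T$ be the least power of two such that, with $L:=1+\log_2T$,
\begin{align}\label{eq:T}
T\ge C_0\,LR^2\log(2p)/(\epsilon\Gamma),
\end{align}
where $C_0$ is a large constant.

\paragraph{Regularizer.}
Let $\psi(u):=\sum_j\psi_0(u_j)$, where $\psi_0(0)=\psi_0'(0)=0$. For $|a|\le R$ we set $\psi_0''(a):=2p/2^i$, where the integer $i$ satisfies $2^i\le1+p|a|/R<2^{i+1}$. Beyond $[-R,R]$ we keep $\psi_0''$ constant. On $[-R,R]$,
\[
\frac{2R}{|a|+R/p}\le\psi_0''(a)\le\frac{4R}{|a|+R/p}.
\]
On the ball $\|u\|_1\le R$ this gives $\sum_j1/\psi_0''(u_j)\le1$. By Cauchy--Schwarz, $\sum_j\psi_0''(u_j)\Delta_j^2\ge\|\Delta\|_1^2$ there. So on the ball
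\begin{align}\label{eq:psi}
D(u,u'):=\psi(u)-\psi(u')-\langle\nabla\psi(u'),u-u'\rangle\ge\tfrac12\|u-u'\|_1^2,\qquad\|\nabla\psi(u)\|_\infty\le4R\ln(2p).
\end{align}

\paragraph{Blocks.}
A \emph{block} is a dyadic interval $I=\{j2^i+1,\dots,(j+1)2^i\}$ of length at most $T$. Let $I^-$ and $I^+$ be the previous and the next block of the same length. Sums over blocks range over the blocks inside $[T]$. These form a binary tree with $L$ levels. Put $u_t:=0$ for $t\le0$, and let
\[
\ov u_I:=\frac1{|I|}\sum_{t\in I}u_t,\qquad\Delta_I:=\ov u_I-\ov u_{I^-}.
\]
When block $I$ ends, we request an $L|I|$-accurate product $f_I=F\Delta_I+\beta_I$, where $\beta_I$ is its error.

We define predictions $a_I$ and corrections $e_I$ from these products. If $I$ has children $J$ and $J^+$, then
\begin{align}\label{eq:ae}
a_J:=\tfrac12f_{J^-},\qquad a_{J^+}:=\tfrac12f_{J^-}+f_J,\qquad e_I:=f_I-\tfrac12f_{J^-}-f_J-\tfrac12f_{J^+}.
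\end{align}
For the root we set $a_{[T]}:=0$, and for a leaf we set $e_I:=f_I$. For blocks before time $1$ we set $f_I=\beta_I=e_I=0$.

\paragraph{Iteration.}
For $t=1,\dots,T$, let $g_t:=\sum_{I\ni t}(a_I+e_{I^-})$. This vector involves only blocks that end before $t$. With a constant $\Lambda$ chosen below, set
\begin{align}\label{eq:iter}
u_t:=\argmin_{\|u\|_1\le R}\Big\{\langle g_t-Fu^*,u\rangle+\Phi(u)+\Lambda\sum_{I\ni t}\frac1{|I|^2}\sum_{s\in I^-}D(u,u_s)\Big\}.
\end{align}
The optimality condition provides $\xi_t\in\partial\Phi(u_t)$ and a normal vector $\nu_t$ with $\langle\nu_t,u_t\rangle=R\|\nu_t\|_\infty$, such that
\begin{align}\label{eq:kkt}
g_t-Fu^*+\xi_t+\nu_t+\Lambda m_t=0,\qquad m_t:=\sum_{I\ni t}\frac1{|I|^2}\sum_{s\in I^-}\big(\nabla\psi(u_t)-\nabla\psi(u_s)\big).
\end{align}
We store the block sums of $u_s$ and of $\nabla\psi(u_s)$. The objective in~\eqref{eq:iter} is separable and strongly convex, with $O(\log2p)$ quadratic pieces per coordinate. As a function of the Lagrange multiplier of the ball, each coordinate of the minimizer is piecewise linear with $O(\log2p)$ pieces, and its absolute value is nonincreasing. Sorting the breakpoints therefore yields $u_t$ and $\xi_t$ exactly in time $\wt O(p)$. The parameters of the $2T-1$ products sum to $L^2T$.

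\subsection{Bounding the Errors}

Define
\[
\cS:=\sum_I\|\Delta_I\|_1^2,\qquad\cD:=\sum_{t=1}^T|u_t-u^*|_F^2,\qquad\cN^2:=\sum_I|I|^2\big(\|\beta_I\|_\infty^2+\|e_I\|_\infty^2\big).
\]

\begin{lemma}\label{lem:noise}
We have $\cN^2=O(\cS+\cD+T|u^*|_F^2)$.
\end{lemma}

\begin{proof}
Definition~\ref{def:product} gives $|I|^2\|\beta_I\|_\infty^2\le2\|\Delta_I\|_1^2+2|I|\,|\Delta_I|_F^2/L$. By convexity, $|I|\,|\Delta_I|_F^2\le2\sum_{t\in I\cup I^-}|u_t-u^*|_F^2$. Over each of the $L$ levels, the right side sums to at most $4\cD+2T|u^*|_F^2$. This bounds the contribution of the $\beta_I$.

For a leaf, $\|e_I\|_\infty\le\|\Delta_I\|_1+\|\beta_I\|_\infty$. If $I$ has children $J,J^+$, then $\Delta_I=\frac12\Delta_{J^-}+\Delta_J+\frac12\Delta_{J^+}$. The exact products therefore cancel in~\eqref{eq:ae}, and $e_I=\beta_I-\frac12\beta_{J^-}-\beta_J-\frac12\beta_{J^+}$. Each error vector occurs in $O(1)$ of these expressions.
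\end{proof}

\begin{lemma}\label{lem:error}
We have
\[
\Big|\sum_t\langle g_t-Fu_t,u_t-u^*\rangle\Big|=O\big(\cN\sqrt{\cS+LR^2}\big),\qquad\Big\|\sum_t(g_t-Fu_t)\Big\|_\infty=O(\cN\sqrt L).
\]
\end{lemma}

\begin{proof}
For a right child $J$, let $\sigma_J(t)$ be $1$ on $J$, $-1$ on its sibling $J^-$, and $0$ elsewhere. The Haar expansion of the iterates is
\[
u_t=\Delta_{[T]}+\tfrac12\sum_{J\text{ right child}}\sigma_J(t)\Delta_J.
\]
If $I$ has children $J,J^+$, then~\eqref{eq:ae} gives
\[
e_I+a_J=f_I-f_J-\tfrac12f_{J^+},\qquad e_I+a_{J^+}=f_I-f_{J^+}+\tfrac12f_{J^+}.
\]
Summing along the path from the root to the leaf $\{t\}$, we get
\[
\sum_{I\ni t}(a_I+e_I)=f_{[T]}+\tfrac12\sum_{J\text{ right child}}\sigma_J(t)f_J.
\]
Hence
\begin{align}\label{eq:diff}
g_t-Fu_t=\beta_{[T]}+\tfrac12\sum_{J\text{ right child}}\sigma_J(t)\beta_J+\sum_{I\ni t}(e_{I^-}-e_I).
\end{align}
The sum of~\eqref{eq:diff} over $t$ is $T\beta_{[T]}-\sum_{I\ni T}|I|e_I$, which gives the second bound. For the first bound, summation by parts on each level gives
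\begin{align*}
\sum_t\langle g_t-Fu_t,u_t-u^*\rangle={}&T\langle\beta_{[T]},\ov u-u^*\rangle+\tfrac12\sum_{J\text{ right child}}|J|\langle\beta_J,\Delta_J\rangle\\
&+\sum_{I\not\ni T}|I|\langle e_I,\Delta_{I^+}\rangle-\sum_{I\ni T}|I|\langle e_I,\ov u_I-u^*\rangle.
\end{align*}
Now use $\|\ov u_I-u^*\|_1\le2R$, H\"older's inequality and Cauchy--Schwarz.
\end{proof}

\subsection{Proof of Main Statement}

\begin{proof}[Proof of Theorem~\ref{thm:md}]
The three-point identity reads
\[
\langle\nabla\psi(u_t)-\nabla\psi(u_s),u_t-u^*\rangle=D(u_t,u_s)+D(u^*,u_t)-D(u^*,u_s).
\]
Average it over $t\in I$ and $s\in I^-$, and sum over $I$. By~\eqref{eq:psi} and convexity, the first term contributes at least $\frac12\|\Delta_I\|_1^2$ for each $I$. The other two terms telescope on each level. So
\[
\sum_t\langle m_t,u_t-u^*\rangle\ge\tfrac12\cS-L\,D(u^*,0)\ge\tfrac12\cS-O(LR^2\log2p).
\]
Lemmas~\ref{lem:noise} and~\ref{lem:error} and the AM-GM inequality give an absolute constant $C_1$, independent of $\Lambda$, with
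\[
\Big|\sum_t\langle g_t-Fu_t,u_t-u^*\rangle\Big|\le\tfrac12\cD+T|u^*|_F^2+C_1(\cS+LR^2).
\]
Also $\langle\nu_t,u_t-u^*\rangle\ge\frac R2\|\nu_t\|_\infty$. Set $\Lambda:=2C_1+2$. Take the inner product of~\eqref{eq:kkt} with $u_t-u^*$ and sum over $t$. By~\eqref{eq:T},
\begin{align}\label{eq:energy}
\tfrac12\cD+\cS+\frac R2\sum_t\|\nu_t\|_\infty+\sum_t\langle\xi_t,u_t-u^*\rangle\le T|u^*|_F^2+O(LR^2\log2p)\le T(|u^*|_F^2+\epsilon\Gamma).
\end{align}
This proves the first claim.

By the hypotheses on $u^*$, the first three terms of~\eqref{eq:energy} sum to at most $3\Gamma T$. Hence $\frac1T\sum_t\|\nu_t\|_\infty\le6\Gamma/R=\epsilon/2$ and $\cN=O(\sqrt{\Gamma T})$. The sum $\sum_tm_t$ telescopes on each level, so by~\eqref{eq:psi} its $\ell_\infty$ norm is $O(LR\log2p)$. Averaging~\eqref{eq:kkt} and using Lemma~\ref{lem:error}, we get
\[
\|F(\ov u-u^*)+\ov\xi\|_\infty\le\frac\epsilon2+O\Big(\sqrt{\frac{L\Gamma}T}+\frac{LR\log2p}T\Big)\le\epsilon,
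\]
where the last step follows from~\eqref{eq:T}.
\end{proof}

\section{Algorithm for One Step}\label{sec:step}

This section builds the solver that the IPM calls in each iteration. Section~\ref{sec:sample} samples rows and defines a monotone matrix $F$. Section~\ref{sec:ds} gives a data structure for products with $F$. Section~\ref{sec:feas} restores exact feasibility.

\subsection{Main Statement}

\begin{theorem}\label{thm:step}
Let $B\in\R^{n\times d}$ have full column rank, where $n\ge2$, and let admissible weights $\tau$ be given. Let $d\le\Gamma\le d\poly\log n$. Let $\Phi$ be a simple function on $\R^n$ with $\langle\xi,v\rangle\ge-\Gamma$ whenever $\xi\in\partial\Phi(v)$. With probability $1-\delta$, in time $\wt O((nd+d^\omega)\log(2/\delta))$, we can find $v\in\R^n$, $h\in\R^d$ and $T=\wt O(d)$ pairs $(v_t,\xi_t)$ with $\xi_t\in\partial\Phi(v_t)$ and averages $\ov v,\ov\xi$, such that
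\begin{gather*}
B^\top v=0,\qquad\|v-\ov v\|_\infty\le0.01,\\
|(Bh+\ov\xi)_i|\le0.01\tau_i\ \text{ for all }i,\qquad\frac1T\sum_t\langle\xi_t,v_t\rangle\le0.01\Gamma.
\end{gather*}
\end{theorem}

\subsection{Row Sampling}\label{sec:sample}

Let $A$ be the matrix with rows $a_i:=b_i/\tau_i$, so that $H_\tau=\sum_i\tau_ia_ia_i^\top$. Choose a power of two $\ell$ such that $\lambda:=\ell/\|\tau\|_1$ lies between $C\log^2n$ and $2C\log^2n$, for a large constant $C$. Thus $\ell=\wt O(d)$. Let $S\in\R^{\ell\times d}$ have independent rows $s_j$, each equal to $a_i$ with probability $\tau_i/\|\tau\|_1$. Put $H:=S^\top S$ and $\rho(z):=\min\{z^2,|z|\}$.

\begin{lemma}\label{lem:sample}
With probability at least $0.9$, the following hold for all $h\in\R^d$:
\begin{enumerate}[label=(\roman*)]
\item $H\succeq H_\tau$;
\item $\|Sh\|_1\le2\lambda\|Bh\|_1$;
\item $E(h):=\sum_i\tau_i\rho(a_i^\top h)\le\max\{1,\sum_j\rho(s_j^\top h)\}$.
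\end{enumerate}
\end{lemma}

\begin{proof}
Change coordinates so that $H_\tau=I$. Then $\|a_i\|_2\le1$ by~\eqref{eq:adm}, and
\begin{align}\label{eq:expand}
h=\sum_i\tau_i(a_i^\top h)a_i.
\end{align}
Since $\E H=\lambda I$, the matrix Chernoff bound gives (i) with probability $0.99$.

\textbf{Part (ii).} We follow~\cite{tal90,cp15}. By~\eqref{eq:expand}, the set $\{h:\|Bh\|_1\le1\}$ lies in the convex hull of the vectors $\pm a_i$. Also $\E\|Sh\|_1=\lambda\|Bh\|_1$. Symmetrization and the contraction principle~\cite{lt91}, with random signs $\sigma_j$, give
\[
\E\sup_{\|Bh\|_1\le1}\big(\|Sh\|_1-\lambda\|Bh\|_1\big)\le2\,\E\max_i\Big|\sum_j\sigma_js_j^\top a_i\Big|=O(\sqrt{\lambda\log n}+\log n).
\]
The last step is Bernstein's inequality: the summands are bounded by $1$ and have total variance at most $\lambda$. The supremum is nonnegative, so Markov's inequality gives (ii) with probability $0.99$.

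\textbf{Part (iii), approximation by few rows.} Suppose $E(h)\le K$. We claim that $\|h\|_2\le K+\sqrt K$, and that some $h'$ in the span of at most $56K$ rows satisfies $\|A(h-h')\|_\infty\le\frac13$.

Since $\diag(\tau)^{1/2}A$ has orthonormal columns, the terms of~\eqref{eq:expand} with $|a_i^\top h|\le1$ sum to a vector of norm at most $\sqrt K$. The coefficients of the other terms have $\ell_1$ norm at most $K$. This proves the first claim. Among the latter coefficients, round each one of absolute value less than $1$ to $0$ or to its sign, independently and without bias. The expected number of nonzero coefficients is at most $K$, and so is the expected squared norm of the error in the sum. In some outcome both are at most $2K$.

So $h$ is within squared distance $(\sqrt K+\sqrt{2K})^2\le6K$ of the span of at most $2K$ rows. Let $h'$ be the projection of $h$ onto this span. While some row has $|a_i^\top(h-h')|>\frac13$, add it to the span and update $h'$. Each addition lowers the squared distance by more than $\frac19$, so there are at most $54K$ additions. This proves the second claim.

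\textbf{Part (iii), a union bound.} For $j\ge1$, consider the sets $Z=\{i:|a_i^\top h'|>\frac23\}$ with $h'$ in the span of at most $j$ rows. There are $n^{O(j)}$ such sets, because $2n$ hyperplanes divide a $j$-dimensional space into at most $(4n+1)^j$ faces. Write $\tau(Z)=\sum_{i\in Z}\tau_i$, and let $N_Z$ count the samples that fall in $Z$. Then $\E e^{-N_Z}\le e^{-\lambda\tau(Z)/2}$. So with probability $0.99$, for all $j$ and all such $Z$,
\begin{align}\label{eq:count}
N_Z\ge\lambda\tau(Z)/2-O(j\log n).
\end{align}

\textbf{Part (iii), conclusion.} Suppose $E:=E(h)\ge1$. By the first claim, every $\rho(a_i^\top h)$ is at most $2E$, so
\[
E=\int_0^{2E}\tau(\{i:\rho(a_i^\top h)>t\})\,\mathrm dt.
\]
The range $t\le E/(16d)$ contributes at most $E/2$. Hence some $t\in(0,2E]$ satisfies
\[
\tau(\{i:\rho(a_i^\top h)>t\})\ge\frac K{2\ln(32d)},\qquad\text{where }K:=E/t\ge\tfrac12.
\]
Let $\theta>0$ satisfy $\rho(\theta)=t$. Since $\rho(xy)\ge\rho(x)\rho(y)$, we have $E(h/\theta)\le K$. Apply the second claim to $h/\theta$, and let $Z$ be the set of the resulting $h'$. It contains all $i$ with $|a_i^\top h|>\theta$, and only $i$ with $|a_i^\top h|>\theta/3$. By~\eqref{eq:count} and the choice of $\lambda$, we get $N_Z\ge9K$. Each of these samples has $\rho(s_j^\top h)\ge t/9$. Therefore $\sum_j\rho(s_j^\top h)\ge Kt=E$.
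\end{proof}

From now on we assume (i)--(iii). For $u=(q,y)\in\R^n\times\R^\ell$ define
\[
h(u):=H^{-1}(A^\top q+S^\top y),\qquad r(u):=y-Sh(u),\qquad Fu:=(Ah(u),\ r(u)).
\]
We assign the weight $\tau_j:=1$ to each of the last $\ell$ coordinates of $u$. The symbol $\tau$ without an index still denotes the original vector in $\R^n$.

\begin{lemma}\label{lem:F}
The matrix $F$ is monotone and has entries in $[-1,1]$. For all $u=(q,y)$ and all $i$,
\[
S^\top r(u)=-A^\top q,\qquad|u|_F^2=\|r(u)\|_2^2\le\sum_ju_j^2/\tau_j,\qquad\sum_j\tau_jF_{ij}^2\le2.
\]
\end{lemma}

\begin{proof}
With the orthogonal projection $\Pi:=I-SH^{-1}S^\top$, we have
\[
F=\begin{bmatrix}AH^{-1}A^\top&AH^{-1}S^\top\\-SH^{-1}A^\top&\Pi\end{bmatrix}.
\]
By (i) and~\eqref{eq:adm}, $a_i^\top H^{-1}a_i\le1$, which bounds the entries. The vector $r(u)=\Pi y-SH^{-1}A^\top q$ is a difference of orthogonal vectors. So $S^\top r(u)=-A^\top q$ and
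\[
\|r(u)\|_2^2=q^\top AH^{-1}A^\top q+y^\top\Pi y=u^\top Fu.
\]
The upper bound follows from $AH^{-1}A^\top\preceq AH_\tau^{-1}A^\top\preceq\diag(\tau)^{-1}$. Finally, $\sum_{j\le n}\tau_j(a_i^\top H^{-1}a_j)^2\le1$ by (i), $\|SH^{-1}a_i\|_2\le1$, and the rows of $\Pi$ have norm at most $1$. Every row of $S$ is a row of $A$, so these three facts give the last inequality.
\end{proof}

\subsection{A Data Structure for Approximate Products}\label{sec:ds}

\begin{lemma}\label{lem:ds}
After preprocessing in time $\wt O(nd+d^\omega)$, we can answer $\wt O(d)$ adaptively chosen queries $(\Delta,K)$. With high probability, every answer is a $K$-accurate product for $\Delta$ and takes time $\wt O(nK)$.
\end{lemma}

\begin{proof}
It suffices to achieve $O(\sqrt{\log n})$ times the error of Definition~\ref{def:product} when $K\ge\log n$ is a power of two, because we may increase $K$ by a factor $\Theta(\log n)$. For $K>d$ we multiply exactly, in time $\wt O(nd)$. So assume $K\le d$ and $\Delta\ne0$.

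\textbf{Preprocessing.} Let $W\in\R^{\ell\times\ell}$ be the orthogonal Walsh--Hadamard matrix times a diagonal matrix of random signs. By Hoeffding's inequality, with high probability
\begin{align}\label{eq:flat}
\|Wg\|_\infty^2=O(\log n)/\ell
\end{align}
for every standard basis vector $g$ and every $g=SH^{-1}a_i$. We compute the following.
\begin{itemize}
\item The matrices $H^{-1}$, $SH^{-1}$ and $WSH^{-1}$.
\item For each future query, an independent JL matrix $J$ with $O(\log n)$ rows, and $JSH^{-1}$. These products are computed in one batch.
\item For each power of two $K\le d$, a matrix $\Sigma$ from Lemma~\ref{lem:cs} with $s$ a large constant times $Kn/d$, and $\Sigma A$. If $Kn/d\le d$, we also compute $\Sigma AH^{-1}$.
\end{itemize}
This takes time $\wt O(nd+d^\omega)$.

\textbf{Step 1: sparsifying the query.} Let $\theta_0:=\|\Delta\|_1/K$. Round each coordinate with $|\Delta_j|<\tau_j\theta_0$ to $0$ or to $\sign(\Delta_j)\tau_j\theta_0$, independently and without bias. Call the result $\wh\Delta=(q,y)$, and let $\zeta:=\wh\Delta-\Delta$, so that $|\zeta_j|\le\tau_j\theta_0$.

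The total weight of the support of $\wh\Delta$ has mean at most $K$, so it is $O(K)$ with high probability. Then $q$ has $O(Kn/d)$ nonzero entries, $y$ has $O(K)$ nonzero entries, and $\|\wh\Delta\|_1=O(K\theta_0)$. Lemma~\ref{lem:F} and Hoeffding's inequality give, with high probability,
\begin{align}\label{eq:round}
|\zeta|_F^2\le\theta_0\|\zeta\|_1=O(K\theta_0^2),\qquad\|F\zeta\|_\infty=O(\theta_0\sqrt{\log n}).
\end{align}
We compute $b:=A^\top q+S^\top y$ in time $O(nK)$. It remains to approximate $F\wh\Delta=(z,r)$, where $h:=H^{-1}b$, $z:=Ah$ and $r:=y-Sh$.

\textbf{Step 2: finding the scale.} From $Jr=Jy-JSH^{-1}b$ we obtain a number $\theta$ between $\theta_0+\|r\|_2/\sqrt K$ and twice that value. Since $\|r\|_2=|\wh\Delta|_F$, inequality~\eqref{eq:round} gives $\theta=O(\|\Delta\|_1/K+|\Delta|_F/\sqrt K)$. So error $O(\theta\sqrt{\log n})$ is enough.

We have $Sh=y-r$, and $\rho(x+x')\le2|x|+4x'^2$ for all real $x,x'$. Hence $\sum_j\rho(s_j^\top h/\theta)=O(K)$. Lemma~\ref{lem:sample}(iii) and $\tau_i\ge d/n$ now give
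\begin{align}\label{eq:few}
\sum_i\min\{z_i^2/\theta^2,1\}=O(Kn/d).
\end{align}

\textbf{Step 3: estimating entries.} Draw fresh uniform indices $j_1,\dots,j_K\in[\ell]$. With $W_j$ the $j$-th row of $W$, viewed as a column vector, set
\[
\wh r:=\frac\ell K\sum_{\iota=1}^K(Wr)_{j_\iota}W_{j_\iota},\qquad\wh h:=H^{-1}S^\top(y-\wh r).
\]
The fast Hadamard transform and the stored matrices give both vectors in time $\wt O(Kd)$. For each $g$ in~\eqref{eq:flat}, the error $g^\top(\wh r-r)$ has mean zero and variance at most
\[
\frac\ell K\sum_j(Wg)_j^2(Wr)_j^2=O(\theta^2\log n).
\]
This covers the coordinates of $\wh r-r$. It also covers $a_i^\top\wh h-z_i=(SH^{-1}a_i)^\top(r-\wh r)$. Repeat $O(\log n)$ times, and let $\wt r_j$ and $\wt z_i$ be the medians of $\wh r_j$ and of $a_i^\top\wh h$. With high probability all medians have error at most $\theta_1:=C'\theta\sqrt{\log n}\ge\theta$, for a large constant $C'$. Define the \emph{ideal answer} to be $(\wt z,\wt r)$, with $\wt z_i$ replaced by $0$ whenever $|\wt z_i|\le2\theta_1$. Its error is at most $3\theta_1$, and it keeps $\wt z_i$ only if $|z_i|>\theta$.

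\textbf{Step 4: locating entries.} Compute $\Sigma z=\Sigma AH^{-1}b$. If $Kn/d\le d$, we use the stored product. Otherwise we first form $h$, in time $O(d^2)\le O(nK)$. Either way the cost is $\wt O(nK)$. Recover estimates by Lemma~\ref{lem:cs}, and call $i$ a candidate if its estimate exceeds $2\theta/3$ in absolute value. If recovery succeeds, then all $i$ with $|z_i|>\theta$ are candidates, and all candidates have $|z_i|>\theta/3$. By~\eqref{eq:few} there are $O(Kn/d)$ candidates. We evaluate $\wt z_i$ only for them, in time $\wt O(d)$ each, and thereby obtain exactly the ideal answer.

\textbf{Adaptivity.} Steps 1--3 use randomness that is independent of the query, apart from the fixed event~\eqref{eq:flat}. Consider the run in which every query receives its ideal answer. That run does not depend on the matrices $\Sigma$. So with high probability recovery succeeds for all of its vectors $z$. On this event, by induction on the queries, the actual run is identical to it.
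\end{proof}

By Lemma~\ref{lem:ds}, an application of Theorem~\ref{thm:md} to $F$ with $\Gamma=\wt O(d)$ and $1/\epsilon=\wt O(1)$ takes time $\wt O(nd+d^\omega)$ and succeeds with high probability.

\subsection{Restoring Feasibility}\label{sec:feas}

\begin{lemma}\label{lem:feas}
Given $r\in\R^\ell$, with high probability and in time $\wt O(nd+d^\omega)$ we can find $v'$ with $B^\top v'=S^\top r$ and $\|v'\|_\infty\le5\lambda\|r\|_\infty$.
\end{lemma}

\begin{proof}
Assume $\|r\|_\infty=1$. Lemma~\ref{lem:sample}(ii) gives $r^\top Sh\le2\lambda\|Bh\|_1$ for all $h$. By duality there is $v^*$ with $B^\top v^*=S^\top r$ and $\|v^*\|_\infty\le2\lambda$. Let $u^*:=(\tau\circ v^*,0)$. Then $h(u^*)=H^{-1}S^\top r$, so we can compute $Fu^*$. Moreover $\|u^*\|_1\le2\ell$ and $|u^*|_F^2\le\|r\|_2^2\le\ell$.

Let $\Phi(q,y)$ be $0$ if $|q_i|\le2\lambda\tau_i$ for all $i$, and $+\infty$ otherwise. Its subgradients vanish on the $y$ coordinates and satisfy $\langle\xi,u-u^*\rangle\ge0$. Theorem~\ref{thm:md} with $\Gamma=2\ell$ and $\epsilon=\frac12$ returns $\ov u=(\ov q,\ov y)$ such that $r':=r(\ov u-u^*)$ has $\|r'\|_\infty\le\frac12$. Let $v_i:=\ov q_i/\tau_i$. Then $\|v\|_\infty\le2\lambda$, and Lemma~\ref{lem:F} gives
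\[
S^\top r=B^\top v+S^\top r'.
\]
Repeat with $r'$. After $O(\log n)$ rounds, the vectors $v$ sum to a vector of $\ell_\infty$ norm at most $4\lambda$, and the remainder $r''$ has $\|r''\|_\infty\le1/(n\ell)$. Every row of $S$ is some $b_i/\tau_i$ with $\tau_i\ge1/n$. So we can write $S^\top r''=B^\top v''$ directly, with $\|v''\|_\infty\le1$.
\end{proof}

\subsection{Proof of Main Statement}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Apply Theorem~\ref{thm:md} to $F$ and the function $(q,y)\mapsto\sum_i\Phi_i(q_i/\tau_i)$, with $u^*=0$ and $\epsilon=1/(500\lambda)$. Write the iterates as $u_t=(\tau\circ v_t,y_t)$. Their subgradients have the form $((\xi_{t,i}/\tau_i)_i,0)$ with $\xi_t\in\partial\Phi(v_t)$. With $h:=h(\ov u)$ and $r:=r(\ov u)$, the theorem gives
\[
\frac1T\sum_t\langle\xi_t,v_t\rangle\le\epsilon\Gamma,\qquad|(Bh+\ov\xi)_i|\le\epsilon\tau_i,\qquad\|r\|_\infty\le\epsilon.
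\]
By Lemma~\ref{lem:F}, $B^\top\ov v=-S^\top r$. Take $v'$ from Lemma~\ref{lem:feas} and set $v:=\ov v+v'$. Then $B^\top v=0$ and $\|v-\ov v\|_\infty\le0.01$.

One attempt succeeds within its time bound with probability at least $1/2$. The four conclusions can be checked in time $\wt O(nd)$. So $O(\log(2/\delta))$ attempts suffice.
\end{proof}

\section{Wide-Neighborhood IPM Analysis}\label{sec:ipm}

This section proves Theorem~\ref{thm:box}. If $c=0$, then $x=0$ is optimal, so assume $c\ne0$. Let
\[
\ov n:=n+d,\qquad\eta:=\frac1{100\lceil\log_2\ov n\rceil},\qquad G:=\frac4\eta,\qquad W_0:=1000\,G^2d.
\]

\subsection{Preliminaries}

Each coordinate $i\in[n]$ has two \emph{sides} $(i,\sigma)$, where $\sigma=\pm1$. A \emph{state} consists of $x\in(-1,1)^n$, $y\in\R^d$, slacks $s_{i\sigma}>0$ and $\mu>0$, such that
\begin{align}\label{eq:dual}
\sum_\sigma\sigma s_{i\sigma}=(c+My)_i\qquad\text{for all }i\in[n].
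\end{align}
For a state, define
\[
x_{i\sigma}:=1+\sigma x_i,\qquad w_{i\sigma}:=\frac{x_{i\sigma}s_{i\sigma}}\mu,\qquad W:=\sum_{i,\sigma}w_{i\sigma},\qquad e:=\frac{N^{-\top}M^\top x-Ny}{\sqrt\mu}.
\]

\begin{lemma}[Duality gap]\label{lem:gap}
Let $\mathrm{gap}(x,y):=f(x)+\frac12\|Ny\|_2^2+\|c+My\|_1$. For all $x,y$ we have $f(x)-\min_{[-1,1]^n}f\le\mathrm{gap}(x,y)$. In a state, $\mathrm{gap}(x,y)\le\mu(W+\frac12\|e\|_2^2)$.
\end{lemma}

\begin{proof}
For every $x'$ we have $f(x')\ge(c+My)^\top x'-\frac12\|Ny\|_2^2$, which gives the first claim. Next, $\mathrm{gap}(x,y)=\frac\mu2\|e\|_2^2+(c+My)^\top x+\|c+My\|_1$. By~\eqref{eq:dual}, the last two terms sum to at most $\sum_{i,\sigma}(1+\sigma x_i)s_{i\sigma}=\mu W$.
\end{proof}

Let $\chi_i:=1-|x_i|$ for $i\le n$, and $\chi_i:=\sqrt\mu$ for $n<i\le\ov n$. Define
\[
B:=\diag(\chi)\begin{bmatrix}M\\-N\end{bmatrix}\in\R^{\ov n\times d},\qquad\tau^*:=\tau^*(B),\qquad\kappa_i:=\frac{\tau_i^*}{\chi_i}\cdot\frac\mu{\sum_\sigma s_{i\sigma}}\quad(i\le n).
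\]
The matrix $B$ has full column rank. The number $\kappa_i$ converts the error of Theorem~\ref{thm:step} into a relative error in the slacks. A state is \emph{good} if
\[
W\le W_0,\qquad\|e\|_\infty\le1,\qquad\kappa_i\le2\ \text{ for all }i\in[n].
\]
For $v\in\R^{\ov n}$, we write $v_\ext$ for its last $d$ coordinates.

\subsection{Deriving the Step}\label{sec:derive}

For $g\ge-1$, let $\phi_g$ be a continuous convex function on $[-1,\infty)$ with $\phi_g'(\alpha)=\min\{\alpha-g,1\}$, extended by $+\infty$. If $-z\in\partial\phi_g(\alpha)$, then
\begin{align}\label{eq:curve}
\alpha\ge-1,\qquad z\ge-1,\qquad o:=\alpha+z-g\ge0,\qquad-\alpha z\ge o-g^2/4.
\end{align}
The first three inequalities are immediate, and one of them is an equality. If $o=0$, the last inequality says $\alpha z\le(\alpha+z)^2/4$. If $\alpha$ or $z$ equals $-1$, then $-\alpha z=o+g+1\ge o$.

In a good state, compute admissible weights $\tau$ for $B$. Call a side \emph{light} if $w_{i\sigma}\le2\tau_i$. Set $g_{i\sigma}:=G$ for light sides and $g_{i\sigma}:=-1$ for the others. By~\eqref{eq:adm}, the values $w_{i\sigma}$ of the light sides sum to at most $32d$. Hence
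\begin{align}\label{eq:g}
\sum_{i,\sigma}w_{i\sigma}g_{i\sigma}\le-W+0.01W_0,\qquad\sum_{i,\sigma}w_{i\sigma}g_{i\sigma}^2\le W+32G^2d\le1.032\,W_0.
\end{align}
Let $\beta_{i\sigma}:=\sigma\chi_i/x_{i\sigma}\in[-1,1]$, and define the simple function
\[
\Phi(v):=\sum_{i\le n}\sum_\sigma w_{i\sigma}\,\phi_{g_{i\sigma}}(\beta_{i\sigma}v_i)+\tfrac12\|v_\ext+e\|_2^2.
\]
A subgradient $\xi\in\partial\Phi(v)$ has $\xi_\ext=v_\ext+e$ and $\xi_i=-\sum_\sigma w_{i\sigma}\beta_{i\sigma}z_{i\sigma}$, where $-z_{i\sigma}\in\partial\phi_{g_{i\sigma}}(\beta_{i\sigma}v_i)$. At most one side of $i$ is at the boundary of its domain, so the $z_{i\sigma}$ can be read off from $v_i$ and $\xi_i$. Let $o_{i\sigma}$ be as in~\eqref{eq:curve}. By~\eqref{eq:curve}, \eqref{eq:g} and $\|e\|_2^2\le d$,
\begin{align}\label{eq:coercive}
\langle\xi,v\rangle\ge\sum_{i,\sigma}w_{i\sigma}o_{i\sigma}+\tfrac12\|v_\ext\|_2^2-0.26\,W_0.
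\end{align}
We may therefore apply Theorem~\ref{thm:step} to $B$ and $\Phi$ with $\Gamma=W_0$. Let $v$ and $h$ be its output. Let $\ov z_{i\sigma}$ and $\ov o_{i\sigma}$ be the averages of $z_{i\sigma}$ and $o_{i\sigma}$ over its $T$ pairs. From now on, put
\[
\alpha_{i\sigma}:=\beta_{i\sigma}v_i,\qquad z_{i\sigma}:=\ov z_{i\sigma}+\frac{\sigma\mu\,(Bh+\ov\xi)_i}{\chi_i\sum_{\sigma'}s_{i\sigma'}}.
\]
The step is
\begin{align}\label{eq:step}
x_i':=x_i+\eta\chi_iv_i,\qquad y':=y+\eta\mu h,\qquad s'_{i\sigma}:=s_{i\sigma}(1+\eta z_{i\sigma}),\qquad\mu':=(1-\eta/2)\mu.
\end{align}
Note that $x'_{i\sigma}=x_{i\sigma}(1+\eta\alpha_{i\sigma})$.

\subsection{Analysis of One Step}

\begin{lemma}\label{lem:one}
Suppose that the state is good and that the calls to Lemma~\ref{lem:lewis} and Theorem~\ref{thm:step} succeed. Then~\eqref{eq:step} defines a state, and
\[
W'\le W_0,\qquad\|e'\|_\infty\le1,\qquad w'_{i\sigma}\ge2\min\{w_{i\sigma},\tau_i^*\},\qquad\kappa_i'\le\exp(3\eta)\,\kappa_i.
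\]
\end{lemma}

\begin{proof}
\textbf{Feasibility.} Theorem~\ref{thm:step} gives $|\alpha_{i\sigma}-\beta_{i\sigma}\ov v_i|\le0.01$ and $|z_{i\sigma}-\ov z_{i\sigma}|\le0.01\,\tau_i\kappa_i/\tau_i^*\le0.08$. Averaging the linear parts of~\eqref{eq:curve}, we obtain
\begin{align}\label{eq:az}
\alpha_{i\sigma},\,z_{i\sigma}\ge-1.1,\qquad|\alpha_{i\sigma}+z_{i\sigma}-g_{i\sigma}-\ov o_{i\sigma}|\le0.1,\qquad\ov o_{i\sigma}\ge0.
\end{align}
So $x'_{i\sigma}$ and $s'_{i\sigma}$ are positive. Since $w_{i\sigma}\beta_{i\sigma}=\sigma\chi_is_{i\sigma}/\mu$, the definition of $z_{i\sigma}$ gives
\begin{align}\label{eq:Bh}
\sum_\sigma w_{i\sigma}\beta_{i\sigma}z_{i\sigma}=-\ov\xi_i+(Bh+\ov\xi)_i=(Bh)_i.
\end{align}
Equivalently, $\sum_\sigma\sigma s_{i\sigma}z_{i\sigma}=\mu(Mh)_i$. Thus~\eqref{eq:dual} is preserved.

\textbf{The vector $e$.} The equation $B^\top v=0$ gives $N^{-\top}M^\top(x'-x)=\eta\sqrt\mu\,v_\ext$. Also $N(y'-y)=-\eta\sqrt\mu\,(Bh)_\ext$. By Theorem~\ref{thm:step},
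\begin{align}\label{eq:ext}
\|v_\ext-\ov v_\ext\|_\infty\le0.01,\qquad\|(Bh)_\ext+\ov v_\ext+e\|_\infty\le0.04.
\end{align}
So $\sqrt{1-\eta/2}\;e'=e+\eta(v_\ext+(Bh)_\ext)$ is within $0.05\eta$ of $(1-\eta)e$ in $\ell_\infty$. Hence $\|e'\|_\infty\le1$.

\textbf{The sum $W$.} Average~\eqref{eq:coercive} over the $T$ pairs and use the last guarantee of Theorem~\ref{thm:step}. This gives
\begin{align}\label{eq:excess}
\sum_{i,\sigma}w_{i\sigma}\ov o_{i\sigma}+\tfrac12\|\ov v_\ext\|_2^2\le0.27\,W_0.
\end{align}
By~\eqref{eq:g}, \eqref{eq:az} and~\eqref{eq:excess}, $\sum_{i,\sigma}w_{i\sigma}(\alpha_{i\sigma}+z_{i\sigma})\le-0.9W+0.28W_0$. Next,
\[
\sum_{i,\sigma}w_{i\sigma}\alpha_{i\sigma}z_{i\sigma}=\sum_{i\le n}v_i(Bh)_i=-\langle v_\ext,(Bh)_\ext\rangle\le2\|\ov v_\ext\|_2^2+3d\le2W_0,
\]
where the four steps follow from~\eqref{eq:Bh}, $B^\top v=0$, \eqref{eq:ext} and~\eqref{eq:excess}, respectively. Since $\eta\le0.01$ and $W\le W_0$,
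\begin{align*}
(1-\eta/2)W'&=\sum_{i,\sigma}w_{i\sigma}(1+\eta\alpha_{i\sigma})(1+\eta z_{i\sigma})\\
&\le(1-0.9\eta)W+0.3\eta W_0\le(1-0.6\eta)W_0.
\end{align*}

\textbf{The individual products.} If a side is not light, then $w'_{i\sigma}\ge(1-1.1\eta)^2\cdot2\tau_i\ge2\tau_i^*$. If it is light, then by~\eqref{eq:az} one of $\alpha_{i\sigma},z_{i\sigma}$ is at least $G/2-0.05$. So $w'_{i\sigma}\ge2.99(1-1.1\eta)w_{i\sigma}\ge2w_{i\sigma}$.

\textbf{The numbers $\kappa_i$.} Every $\chi_i$ and every $s_{i\sigma}$ is multiplied by at least $1-1.1\eta$. Lemma~\ref{lem:lewis}(ii) with $\theta_i=\chi_i'/\chi_i$ shows that $\tau_i^*/\chi_i$ grows by a factor of at most $(1-1.1\eta)^{-1}$. So $\kappa'_i\le(1-1.1\eta)^{-2}\kappa_i\le\exp(3\eta)\kappa_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:box}}

\begin{proof}
\textbf{Initial point.} Set $x=0$, $y=0$ and $\mu=\|c\|_1/d$. These determine $B$. Compute admissible weights $\tau$, and set $s_{i\sigma}:=\max\{\sigma c_i,0\}+\mu\tau_i$. This is a state with $e=0$, $W\le17d$, $\kappa_i\le1$ and $w_{i\sigma}\ge1/\ov n$. We then repeat the step of Section~\ref{sec:derive}. Assume for now that all randomized calls succeed.

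\textbf{All states are good.} Suppose that states $0,\dots,j-1$ are good. By Lemma~\ref{lem:one}, it remains to show that $\kappa_i\le2$ in state $j$. The same lemma and $\tau_i^*\ge1/\ov n$ show that $w_{i\sigma}\ge1/\ov n$ in states $0,\dots,j$.

Fix $i$, and let $j_0\le j$ be the last state with $\kappa_i\le1$. In each of the states $j_0+1,\dots,j$, the side with $x_{i\sigma}=\chi_i$ shows that
\[
\min_\sigma w_{i\sigma}\le\tau_i^*/\kappa_i<\tau_i^*\le1.
\]
By Lemma~\ref{lem:one}, $\min_\sigma w_{i\sigma}$ therefore at least doubles in each step between these states. It stays in $[1/\ov n,1]$, so $j-j_0\le1+\log_2\ov n$. Hence in state $j$,
\[
\kappa_i\le\exp\big(3\eta(1+\log_2\ov n)\big)\le\exp(0.06)<2.
\]

\textbf{Running time.} By Lemma~\ref{lem:gap}, a good state has $\mathrm{gap}(x,y)\le2\mu W_0$. This is at most $\epsilon\|c\|_1$ after $J=O(\eta^{-1}\log(G/\epsilon))=\wt O(\log(1/\epsilon))$ steps. Give each call to Lemma~\ref{lem:lewis} and Theorem~\ref{thm:step} failure probability $1/(10J)$. With probability at least $1/2$ all calls succeed, and the run takes time
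\[
\wt O\big((\ov nd+d^\omega)J\big)=\wt O\big((nd+d^\omega)\log(1/\epsilon)\big).
\]
At the end we check, in time $\wt O(nd+d^\omega)$, that $x\in[-1,1]^n$ and $\mathrm{gap}(x,y)\le\epsilon\|c\|_1$. By Lemma~\ref{lem:gap} this certifies the output. We restart if the check fails, or if the run breaks down or exceeds its time bound. The expected number of runs is at most two.
\end{proof}

\end{document}
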